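\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\def\Z{{\mathbb Z}}
\def\bP{{\mathbf P}}
\def\bE{{\mathbf E}}
\def\one{{\mathbf 1}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cU{{\mathcal U}}
\def\eps{\varepsilon}
\def\muL{\mu^{\rm L}}
\def\muR{\mu^{\rm R}}
\def\hit{\mathrm{hm}}
\def\Ent{\mathrm{Ent}}
\def\htop{h_{\mathrm{top}}}

\begin{document}

\title{Sandpile Measures on Infinite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the weak limit points of the stationary measures of Abelian
sandpiles on every infinite, connected, locally finite simple graph.
The measures converge along an exhaustion if and only if the unit current
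from a fixed vertex to the sink converges on each edge that lies on a cycle,
and the two limits determine each other. Thus a transient graph has a unique
limit, while the limits on a recurrent graph form an affine image of its
set of potentials. On amenable quasi-transitive graphs, the invariant limit
points are exactly the measures of maximum entropy. In particular, the
critical sandpile on $\Z^d$ has a unique measure of maximum entropy.
These results extend theorems of J\'arai and Lyons for ladders, and answer
questions raised by them, by J\'arai, and by Schmidt and Verbitskiy.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The Abelian sandpile, which goes back to Bak, Tang and Wiesenfeld
\cite{BTW87} and Dhar \cite{Dhar90}, is a Markov chain on height
configurations in a finite part $V$ of a graph $G$. Its stationary measure
$\mu_V$ is uniform on the recurrent configurations, which Majumdar and Dhar
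\cite{MD92} put in bijection with wired spanning trees. The trees have a
unique weak limit as $V \uparrow G$, the wired spanning forest
\cite{Pem91,BLPS01}. But the bijection is not local, so the behaviour of
$\mu_V$ is a separate problem. A survey is given in \cite{Jarai18}.

Convergence of $\mu_V$ was proved for regular trees in \cite{MRS02}, for
$\Z^d$ in \cite{AJ04}, and for further classes of graphs in \cite{Jarai12};
the comb is studied in \cite{KSU26}. The most general result we know is that
of J\'arai and Werning \cite{JW14}: the limit exists if every tree of the
wired spanning forest has one end almost surely (see also \cite{GJ14}).
Some hypothesis is needed. J\'arai and Lyons \cite{JL07} showed that on a
ladder $G_0 \times \Z$, with $G_0$ finite and connected and $|G_0| \ge 2$,
the limit points fill a segment, whose endpoints $\muL \ne \muR$ are the
ergodic measures of maximum entropy. They pointed out the lack of a method
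for general graphs, and J\'arai \cite[Open question 1]{Jarai12} asked under
what conditions the limit is unique.

We answer this for all simple graphs. Let $i_V$ be the unit current from a
fixed vertex to the complement of $V$. Theorem \ref{thm:main} in
Section \ref{ssec:classification} says that, for any exhaustion $(V_n)$,
\[
 \mu_{V_n} \text{ converges}
 \quad\Longleftrightarrow\quad
 i_{V_n} \text{ converges on every edge that lies on a cycle},
\]
and that the limiting measure and these limiting currents determine each
other. In particular, the limit is unique on every transient graph
(Theorem \ref{thm:transient}). On a recurrent graph, the limit points form a
compact convex set, an affine image of the set of potentials
(Theorem \ref{thm:recurrent}). For a ladder, this is the segment of
\cite{JL07}.

J\'arai and Lyons also asked whether the measure of maximum entropy is unique
on graphs, such as $\Z^d$, that have a unique weak limit. Schmidt and
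Verbitskiy \cite{SV09} proved uniqueness for the dissipative sandpile on
$\Z^d$ and left the critical case open. The analogue for spanning forests is
a theorem of Sheffield \cite{Sh06}. Theorem \ref{thm:entropy} in
Section \ref{sec:entropy} shows that on any amenable quasi-transitive graph,
the measures of maximum entropy are the invariant weak limit points. Hence
there is only one unless the graph has two ends. This covers $\Z^d$ for
every $d \ge 2$.

The convergence statements follow from two codings by spanning trees, given
in Section \ref{sec:coding}. Most of the work goes into showing that
different currents produce different limits. On a ladder, this is seen from
a pattern that burns from the left but not from the right. We construct
one-way patterns in every recurrent graph, using the fact that such a graph
contains no infinite binary tree. These patterns allow us to delete vertices,
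and so to separate directions of escape that no finite set separates.
For the entropy theorem, we combine the concentration inequality of Pemantle
and Peres \cite{PP14} with local resampling of the tree.

Multiple edges affect the classification: on $\Z$ with every edge doubled,
$\mu_V$ has a unique limit although $i_V$ does not.

{\bf Open question.} \emph{On a recurrent multigraph, which pairs of
potentials give the same sandpile measure?}

We do not consider avalanches; their finiteness on $\Z^2$ was recently proved
by Bou-Rabee \cite{BR26}. We use without comment the burning test
\cite{Jarai18}, Wilson's algorithm, and basic facts about electrical networks
\cite{LP16}.

\section{Models considered}
\label{sec:models}

Let $G$ be an infinite, connected, locally finite graph without loops or
multiple edges, and fix a vertex $o$. We identify a set of vertices with the
subgraph it induces, and write $\bar A$ for $A$ together with its neighbours.
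For finite $V \subset G$, the multigraph $G_V$ is obtained by identifying
$G \setminus V$ to a single vertex $s$ and removing loops.

A stable configuration has heights $\eta(v) \in \{1, \dots, \deg v\}$. We
always describe it by its \emph{thresholds}
\[
 p(v) := \deg v + 1 - \eta(v).
\]
Let $H$ be a finite connected multigraph with sink $z$, and put $p(z) := 1$.
By the burning test, $p$ is recurrent if and only if it has a \emph{burning
order}: an ordering of the vertices, beginning with $z$, in which every other
vertex $v$ has at least $p(v)$ edges to earlier vertices. The number of
recurrent configurations equals the number $\kappa(H)$ of spanning trees.
Let $\mu^z_H$ be the uniform measure on them. For $H = G_V$ and $z = s$, we
denote the set of recurrent configurations by $\Omega_V$ and the measure by
$\mu_V$. Let $\Omega$ be the set of configurations on $G$ whose restriction
to each finite $V$ lies in $\Omega_V$.

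A \emph{pattern} $\xi$ is an assignment of thresholds to a finite set. The
same letter denotes the corresponding cylinder event. A \emph{local function}
is a finite linear combination of indicators of patterns. An
\emph{exhaustion} is an increasing sequence of finite sets with union $G$.
We write $\cM$ for the set of weak limits of $\mu_{V_n}$ along exhaustions.

The Laplacian is $\Delta f(x) := \sum_{y \sim x} (f(x) - f(y))$, where
neighbours are counted with multiplicity. Let $g_V$ be the inverse of its
restriction to $V \times V$, extended by zero. For $V \ni o$, put
\[
 a_V(x) := g_V(o,o) - g_V(o,x), \qquad
 i_V(x,y) := a_V(y) - a_V(x) \quad (x \sim y).
\]
Then $a_V \ge 0$, and $i_V$ is the unit current from $o$ to $s$, so
$|i_V| \le 1$.

Simple random walk is denoted by $(R_j)$, its law from $z$ by $\bP_z$, and
the first time $j \ge 0$ at which it is in $F$ by $\tau_F$. We write
$\hit^H_F(z,\cdot)$ for the law of $R_{\tau_F}$ when the walk on $H$ starts
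at $z$.

\section{Coding by spanning trees}
\label{sec:coding}

Fix a linear order on the edges of $G$. All graphs below inherit it. If $T$
is a spanning tree rooted at $z$, the \emph{parent edge} $e_v$ is the first
edge on the path from $v$ to $z$, and the \emph{depth} $d(v)$ is the length
of this path.

Our first coding is that of \cite{MD92}. For $v \ne z$, list the edges at $v$
by increasing depth of their other endpoint, breaking ties by the fixed
order. Let $p_T(v)$ be the position of $e_v$ in this list, and let
$p_T(z) := 1$.

\begin{defn}
A finite set $U$ is \emph{closed} for a forest $T$ if exactly $|U|$ edges of
$T$ meet $U$.
\end{defn}

This is a local property of the unrooted forest. If $T$ is a spanning tree
rooted at $z \notin U$, it says that no vertex outside $U$ has its parent in
$U$.

\begin{lemma}
\label{lem:closed}
Let $T$ be a uniform spanning tree of a finite connected multigraph $H$,
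rooted at $z$. Then $p_T$ has law $\mu^z_H$. Moreover, let $z \notin U$, and
condition on values of $(e_v)_{v \notin U}$ that make $U$ closed. Then
$p_T|_U$ is uniform on the recurrent configurations of the wired graph $H_U$.
\end{lemma}

\begin{proof}
The first claim is the case $U = H \setminus \{z\}$ of the second. Under the
conditioning, the depths outside $U$ are fixed, and $(e_v)_{v \in U}$ is a
uniform spanning tree of $H_U$. By the definition of $p_T$, a vertex
$v \in U$ has $d(v) \le k$ if and only if at least $p_T(v)$ edges join it to
vertices of depth less than $k$. Hence ordering $U$ by depth gives a burning
order in $H_U$. By induction on $k$, it also follows that $p_T|_U$ determines
the depths in $U$, and then the parent edges. We thus have an injection
between two sets of size $\kappa(H_U)$.
\end{proof}

The second coding postpones the burning of a given set, as is done in
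\cite{JW14,GJ14}. Here we postpone it again after every step. Burning one
edge at a time, with freedom in the choice of the next step, is a known
device \cite{CLB03,CP05}.

Let $A \subset V$, and let $T$ be a spanning tree of $G_V$ rooted at $s$.
For $y \notin A$, let $\alpha(y)$ be the first vertex of $A \cup \{s\}$ on
the path from $y$ to $s$, with $\alpha(y) := s$ if $y \notin V$. Put
$\alpha := (\alpha(y))_{y \in \bar A \setminus A}$.

\begin{lemma}
\label{lem:delay}
There is a bijection $T \mapsto q_T$ from the spanning trees of $G_V$ to
$\Omega_V$ such that $q_T|_A$ is a function of $\alpha$ and
$(e_v)_{v \in A}$. This function does not depend on $V$, and is injective
when $\alpha$ is fixed.
\end{lemma}

\begin{proof}
Start with only $s$ burnt. Call an edge \emph{available} if it has not been
inspected and joins a burnt vertex to an unburnt one, its \emph{target}.
At each step, inspect the least available edge with target outside $A$. If
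there is none, inspect the least available edge.

We can decide whether the target $v$ burns in two ways. Given a tree $T$, it
burns if the edge is in $T$. Given $q \in \Omega_V$, it burns if this is the
$q(v)$-th inspected edge with target $v$. In both cases every vertex burns,
because $T$ is connected and $q$ has a burning order. Conversely, a run in
which every vertex burns comes from exactly one tree and from exactly one
element of $\Omega_V$. This defines the bijection.

When an edge with target in $A$ is about to be inspected, no parent edge of a
vertex outside $A$ is available. At that time, $y \notin A$ is burnt if and
only if $\alpha(y)$ is burnt. The edge to be inspected is therefore
determined by $\alpha$ and the outcomes of the earlier inspections with
target in $A$. So, given $\alpha$, all these inspections can be reconstructed
from either of $(e_v)_{v \in A}$ and $q_T|_A$, and they determine both.
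\end{proof}

\section{Weak limits}
\label{sec:limits}

\subsection{Transient graphs}

\begin{theorem}
\label{thm:transient}
If $G$ is transient, then $\mu_{V_n}$ converges along every exhaustion, and
the limit does not depend on the exhaustion.
\end{theorem}

\begin{proof}
Fix finite sets $A$ and $F \supset \bar A$, and let $V \supset \bar F$.
Choose a neighbour $v'$ of each $v \in F$. For the uniform spanning tree of
$G_V$,
\begin{equation}
\label{e:det}
 \bP\big(e_v = \{v,v'\} \text{ for all } v \in F\big)
 = \det\big[ g_V(v,w) - g_V(v',w) \big]_{v,w \in F}.
\end{equation}
Indeed, by the directed matrix-tree theorem, the trees in question are
counted by the determinant of the Laplacian on $V$ with row $v$ replaced by
$\delta_v - \delta_{v'}$ for each $v \in F$. Multiplying this matrix by $g_V$
gives \eqref{e:det}. By transience, $g_V$ increases to a finite limit. Hence
the law of $(e_v)_{v \in F}$ has a limit independent of the exhaustion.

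Put $\alpha_F(y) := \alpha(y)$ if the path from $y$ reaches $A$ before
leaving $F$, and $\alpha_F(y) := s$ otherwise. This is a function of
$(e_v)_{v \in F}$. The path from $y$ is a loop-erased random walk, so
\[
 \bP(\alpha_F \ne \alpha)
 \le \sum_{y \in \bar A \setminus A}
 \bP_y(\text{the walk on $G$ visits $A$ after leaving $F$}).
\]
The bound does not involve $V$, and tends to $0$ as $F \uparrow G$. Therefore
the joint law of $\alpha$ and $(e_v)_{v \in A}$ converges. By
Lemma \ref{lem:delay}, so does the law of the thresholds in $A$.
\end{proof}

\subsection{Recurrent graphs}
\label{ssec:recurrent}

In this subsection and the next, $G$ is recurrent. Its connected subgraphs
are then finite or recurrent. On an infinite recurrent graph $H$, Wilson's
algorithm with any root produces the uniform spanning tree $T$
\cite{BLPS01}. We define $\mu^z_H$ as the law of $p_T$ when $T$ is rooted at
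the vertex $z$.

Write $H_n \to H$ if each vertex of $H$ belongs to $H_n$, with the same
incident edges, for all large $n$.

\begin{lemma}
\label{lem:local}
Let $H_n \to H$, where all graphs are connected, and finite or recurrent.
Let $\varphi$ be a local function on $H$.
\begin{itemize}
\item[(i)] $\mu^w_{H_n}(\varphi) \to \mu^w_H(\varphi)$ for every $w \in H$.
\item[(ii)] For $\eps > 0$ there is a finite set $F_0 = F_0(H,\varphi,\eps)$
such that, for every finite $F$ with $F_0 \subset F \subset H$,
\[
 \limsup_{n \to \infty} \, \sup_{z \in H_n}
 \Big| \mu^z_{H_n}(\varphi)
 - \sum_{w \in F} \hit^{H_n}_F(z,w) \, \mu^w_H(\varphi) \Big| < \eps.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi$ depend on the thresholds in $A \ne \emptyset$. Let $S$ be the
smallest subtree of $T$ containing $\bar A$, and define the \emph{gate} of
$z$ to be the vertex of $S$ nearest to $z$ in $T$. If the root has gate $w$,
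then depths in $S$ differ by a constant from distances to $w$. Also,
$w \in A$ only if $w$ is the root. Hence, as in \cite{AJ04,Jarai12},
$\varphi(p_T)$ is a function $\varphi(S,w)$ of $S$ and $w$.

Run Wilson's algorithm with a root in $A$, first from the vertices of
$\bar A$ and then from $z$. This gives
\[
 \mu^z_H(\varphi) = \bE\, \psi_S(z), \qquad
 \psi_S(z) := \sum_{w \in S} \hit^H_S(z,w) \, \varphi(S,w),
\]
and likewise on $H_n$. For fixed $z$, the walks used on $H$ visit finitely
many vertices, so they can be coupled to agree with those on $H_n$ with
probability tending to $1$. This proves (i), and shows that the law of $S$
converges.

On the event $S \subset F$, the strong Markov property on $H_n$ gives
$\psi_S(z) = \sum_w \hit^{H_n}_F(z,w) \psi_S(w)$. Taking expectations and
using (i), we bound the upper limit in (ii) by
$2 \|\varphi\|_\infty \bP(S \not\subset F)$, with the probability computed on
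$H$. This is less than $\eps$ for large $F$.
\end{proof}

By (i), $\mu^z_H$ does not depend on the order of the edges.

\begin{defn}
A \emph{potential} is a function $a : G \to [0,\infty)$ with $a(o) = 0$ and
$\Delta a = -\delta_o$. Given a finite set $F \ne \emptyset$ and a function
$f$ on $F$, let $\hat f(z) := \sum_w \hit^G_F(z,w) f(w)$, and put
\begin{equation}
\label{e:omega}
 \omega^a_F(f) := \hat f(o) + \sum_{y \in F} a(y) \, \Delta \hat f(y).
\end{equation}
\end{defn}

The next lemma belongs to the potential theory of recurrent graphs; see
\cite{NP25b}. Its proof uses the theorem of Nachmias and Peres
\cite[Theorem 1.1]{NP25a} that every infinite recurrent graph has a potential
$a_*$ tending to infinity, meaning that $\{a_* < n\}$ is finite for all $n$.

\begin{lemma}
\label{lem:potential}
The pointwise limits of $a_{V_n}$ along exhaustions are exactly the
potentials. If $a_{V_n} \to a$, then
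$\hit^{G_{V_n}}_F(s,\cdot) \to \omega^a_F$.
\end{lemma}

\begin{proof}
Any limit is clearly a potential. Conversely, let $a$ be a potential tending
to infinity, and put $V_n := \{a < n\}$. The increments of $a$ along the
edges leaving $V_n$ are positive and sum to $1$. So the function
$f_n := g_{V_n}(o,\cdot) + a - n$, which is harmonic in $V_n$, takes values
in $[0,1]$ on $\bar V_n \setminus V_n$, and hence in $V_n$. Bounded harmonic
functions on $G$ are constant, so $a - a_{V_n} = f_n - f_n(o) \to 0$.
A general potential $a$ is approximated by $(1-\eps) a + \eps a_*$, and a
diagonal argument applies.

Let $\hat f_n$ be the extension of $f$ to $G_{V_n}$ that is harmonic off $F$,
including at $s$. On $G_{V_n}$ we have
$\Delta a_{V_n} = \delta_s - \delta_o$, so by symmetry of the Laplacian,
\[
 \hat f_n(s) - \hat f_n(o) = \sum_{y \in F} a_{V_n}(y) \, \Delta \hat f_n(y).
\]
By recurrence, $\hat f_n \to \hat f$ pointwise. This proves the second claim.
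\end{proof}

It follows that $\omega^a_F$ is a probability measure, carried by the
vertices of $F$ that have a neighbour outside $F$. These measures are
\emph{consistent}: for $F \subset F'$, a walk started from $\omega^a_{F'}$
hits $F$ with law $\omega^a_F$.

\begin{theorem}
\label{thm:recurrent}
Let $G$ be recurrent. For each potential $a$, the weak limit
\begin{equation}
\label{e:nu}
 \nu_a := \lim_{F \uparrow G} \sum_{w \in F} \omega^a_F(w) \, \mu^w_G
\end{equation}
exists, and $a \mapsto \nu_a$ is affine and continuous. If $a_{V_n} \to a$,
then $\mu_{V_n} \to \nu_a$. Consequently,
$\cM = \{ \nu_a : a \text{ is a potential} \}$, and $\cM$ is compact and
convex.
\end{theorem}

\begin{proof}
Let $a_{V_n} \to a$. By Lemmas \ref{lem:local} and \ref{lem:potential}, for
every finite $F \supset F_0(G,\varphi,\eps)$,
\[
 \limsup_{n \to \infty} \Big| \mu_{V_n}(\varphi)
 - \sum_{w \in F} \omega^a_F(w) \, \mu^w_G(\varphi) \Big| < \eps.
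\]
Hence $\mu_{V_n}(\varphi)$ converges, and as $F \uparrow G$ the sums converge
to the same limit, uniformly in $a$. Each sum is affine and continuous in $a$
by \eqref{e:omega}. Finally, since $|i_V| \le 1$, every exhaustion has a
subsequence along which $a_{V_n}$ converges, and the convex set of potentials
is compact.
\end{proof}

\subsection{One-way patterns}
\label{ssec:oneway}

To decide when $\nu_a = \nu_b$, we need local functions that detect where the
sink is. We build them from orderings of the following kind.

\begin{defn}
Let $X$ be a connected graph and $x \in X$. Given a finite set $W \ni x$,
call the vertices of $W$ and the components of $X \setminus W$ the
\emph{pieces}. A \emph{thin ordering of $X$ from $x$} consists of such a set
$W$ and a linear order of the pieces, such that
\begin{itemize}
\item[(i)] $x$ comes first, and every other vertex of $W$ has at least one
edge to earlier pieces;
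\item[(ii)] every component of $X \setminus W$ has exactly one edge to
earlier pieces.
\end{itemize}
\end{defn}

\begin{lemma}
\label{lem:thin}
Let $X \subset G$ be connected, let $x \in X$, and let $X_0 \subset X$ be
finite. Then $X$ has a thin ordering from $x$ with $W \supset X_0$.
\end{lemma}

\begin{proof}
A \emph{branch} is a pair $(w,Y)$, where $Y \subset X$ is connected and
$w \in X \setminus Y$ has a neighbour in $Y$. Call it \emph{good} if
$Y \cup \{w\}$ has a thin ordering from $w$, and \emph{bad} otherwise.

Good branches can be spliced into a partial ordering. Suppose that all
neighbours of $Y$ in the graph being ordered have been placed as single
vertices, and that $w$ is the earliest of them. If $(w,Y)$ is good, insert
the pieces of $Y$ directly after $w$. They acquire no new edges to earlier
pieces, so (i) and (ii) are preserved. Now take a finite connected set
containing $X_0$ and $x$, order it so that (i) holds, and splice in the
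components of its complement. We see that it suffices to prove that every
branch is good.

Suppose $(w,Y)$ is bad. Let $N$ be the set of neighbours of $w$ in $Y$, and
pick $u \in N$. Let $Y_u$ consist of $u$ and the components of
$Y \setminus N$ adjacent to $u$. Since $G$ is simple, exactly one edge joins
$Y_u$ to $w$. Begin an ordering of $Y \cup \{w\}$ with $w$, then $Y_u$, then
the vertices of $N \setminus \{u\}$. The remaining components of
$Y \setminus N$ cannot all be spliced in. So there is a bad branch $(u',Y')$,
where $u' \in N$ and $Y'$ is a component of $Y \setminus N$ not adjacent to
$u$.

Repeating this with $u'$ in place of $u$ gives a bad branch $(u'',Y'')$ with
$Y''$ not adjacent to $u'$. Then $u'$ and $u''$ are distinct neighbours of
$w$, and $Y' \cup \{u'\}$ and $Y'' \cup \{u''\}$ are disjoint subsets of $Y$.
Iterating, we find an infinite binary tree as a subgraph of $G$. This
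contradicts recurrence, by Rayleigh's monotonicity principle.
\end{proof}

The next lemma replaces the four-rung pattern in the proof of
\cite[Lemma 7]{JL07}. The counting in it is modelled on the treatment of
minimal configurations in \cite{JW14}.

\begin{lemma}
\label{lem:oneway}
{\bf (One-way patterns)}
Let $H \subset G$ be the disjoint union of connected sets $U$ and $X$, with
finitely many edges between them. Suppose some $x \in X$ has at least two
neighbours in $U$. Then there are a pattern $\zeta$ on a finite set
$W \subset X$ and a constant $c > 0$ such that, for every
$z \in H \setminus W$ and every local function $\varphi$ on $U$,
\begin{equation}
\label{e:oneway}
 \mu^z_H(\one_\zeta \, \varphi) =
 \begin{cases}
 c \, \mu^z_U(\varphi) & \text{if $z \in U$,} \\
 0 & \text{if $z \in X$.}
 \end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Take a thin ordering of $X$ from $x$ whose set $W$ contains all vertices of
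$X$ adjacent to $U$. Let $Y_1, \dots, Y_k$ be the components of
$X \setminus W$, and place $U$ in front as one more piece. Contracting the
pieces gives a finite multigraph $Q$, whose edge set $E_W$ consists of the
edges of $H$ that meet $W$. Orient these from earlier to later pieces. The
resulting orientation $O$ is acyclic, and $U$ is its only source. For
$v \in W$, let $\zeta(v)$ be the indegree of $v$. Each $Y_j$ receives one
edge, at a vertex $y_j$, say. Therefore
\begin{equation}
\label{e:count}
 \sum_{v \in W} \zeta(v) = |E_W| - k.
\end{equation}
Note that $\zeta(v) \ge 2$ whenever $v$ is adjacent to $U$. This holds by
hypothesis for $v = x$, and by property (i) for the other vertices.

First suppose that $H$ is finite. Let $p$ be recurrent for the sink
$z \notin W$, with $p|_W = \zeta$. Orient the edges of $H$ from earlier to
later vertices in a burning order. Each $v \in W$ receives at least
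$\zeta(v)$ edges. In each of the $k$ components of $H \setminus W$ not
containing $z$, the first vertex receives an edge from $W$. By
\eqref{e:count}, this accounts for all of $E_W$. Thus each $v \in W$ receives
exactly $\zeta(v)$ edges, each of these $k$ components receives exactly one,
and the component of $z$ receives none. In particular, we can move the
vertices of each component forward to follow its first vertex directly,
without reversing any edge. So the induced orientation $O'$ of $Q$ is
acyclic. Let $D$ be the set of edges on which $O$ and $O'$ differ, directed
as in $O$.

\emph{Case 1: $z \in Y_j$.} Comparing indegrees, we see that $D$ is a unit
flow from $U$ to $Y_j$. As $O$ is acyclic, $D$ is a directed path. Let its
first edge $e$ lead from $U$ to $v \in W$. Since $\zeta(v) \ge 2$, another
edge enters $v$ in $O$. Extend that edge backwards to a directed path from
$U$ to $v$. This path avoids $e$, and all its edges start at pieces earlier
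than $v$, so it avoids $D$. Together with the reversal of $e$, it forms a
directed cycle in $O'$. Hence no such $p$ exists.

\emph{Case 2: $z \in U$.} Now $D$ has equal in- and outdegrees at every
piece, so it is empty. It follows that $p|_U$ is recurrent on the graph $U$
with sink $z$, that $p(y_j) = 1$, and that $p|_{Y_j}$ is recurrent on $Y_j$
with sink $y_j$. Conversely, any such choices, together with $\zeta$, give a
recurrent $p$: burn the pieces in order.

This proves \eqref{e:oneway} for finite $H$, with
$c = \kappa(U) \prod_j \kappa(Y_j) / \kappa(H)$.

If $H$ is infinite, exhaust it by finite sets $H_n$ that contain $W$ and its
neighbours in $H$, and meet each of $U, Y_1, \dots, Y_k$ in a connected set.
By Lemma \ref{lem:local}(i), we can pass to the limit, provided the constants
$c_n$ stay away from $0$. Fix a spanning tree $t$ of $Q$. Then $c_n$ is the
probability that the uniform spanning tree $T_n$ of $H_n$ satisfies
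$T_n \cap E_W = t$. Extend $t$ to a spanning tree $t'$ of $H_1$ by adding
edges inside the pieces. Wilson's algorithm gives
$c_n \ge \bP(t' \subset T_n) \ge \prod_{v \in H_1} (\deg v)^{-1}$.
\end{proof}

\begin{defn}
Let $H \subset G$ be connected. A function $f$ on the vertices of $H$ is
\emph{observable on $H$} if there is a local function $\varphi$ such that
$f(z) = \mu^z_H(\varphi)$ for all but finitely many $z \in H$.
\end{defn}

Observable functions form a vector space that contains the constants. In the
setting of Lemma \ref{lem:oneway}, any observable function on $U$, extended
by zero, is observable on $H$. In particular, $\one_U$ and $\one_X$ are
observable on $H$.

We now approximate indicators of sets whose boundary may be infinite. By
convention, a $2$-connected graph has at least three vertices.

\begin{lemma}
\label{lem:separate}
Let $K \subset G$ be finite and $2$-connected, and let $Z \subset G$ be
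arbitrary. Let $J$ be the set of vertices outside $K$ that are incident to an
edge between $Z$ and $G \setminus Z$. For each $\eps > 0$ there is an
observable function $f$ on $G$ such that
\[
 |f(z) - \one_Z(z)| \le \eps + \bP_z(\tau_J < \tau_K), \qquad z \in G.
\]
\end{lemma}

\begin{proof}
Enumerate $J$ as $x_1, x_2, \dots$, and define connected sets
$G = H_0 \supset H_1 \supset \cdots$ containing $K$ as follows. If $x_n$
belongs to $H_{n-1}$ and has at least two neighbours in the component of $K$
in $H_{n-1} \setminus \{x_n\}$, let $H_n$ be this component. Otherwise, or if
$n > |J|$, let $H_n := H_{n-1}$. At each nontrivial step,
Lemma \ref{lem:oneway} applies with $U = H_n$ and
$X = H_{n-1} \setminus H_n$. So an observable function on $H_n$, extended by
zero, is observable on $G$.

Let $H$ be the component of $K$ in $\bigcap_n H_n$. Then $H_n \to H$, and
every path to $K$ that avoids $J$ lies in $H$. A self-avoiding path in $H$
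between two vertices of $K$ contains no $x_n$. Indeed, the two neighbours of
$x_n$ on the path would be connected to $K$ in $H_{n-1} \setminus \{x_n\}$,
and $x_n$ would have been removed. Consequently, for each component $Y$ of
$H \setminus K$, the neighbours of $Y$ in $K$ are either all in $Z$ or all
outside $Z$.

Assign each such $Y$ to one of its neighbours in $K$. For $x \in K$, let
$X_x$ consist of $x$ and the components assigned to it. Since $K$ is
$2$-connected, $H \setminus X_x$ is connected and contains two neighbours of
$x$. By Lemma \ref{lem:oneway}, the function
\[
 f_* := \sum_{x \in K \cap Z} \one_{X_x}
\]
is observable on $H$. Say $f_*(w) = \mu^w_H(\varphi)$ off a finite set. Let
$F \subset H$ be a finite set containing this exceptional set, its neighbours
in $H$, and both $K$ and $F_0(H,\varphi,\eps)$. By
Lemma \ref{lem:local}(ii), we can fix $n$ so large that
\begin{equation}
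\label{e:approx}
 \Big| \mu^z_{H_n}(\varphi) - \sum_{w \in F} \hit^{H_n}_F(z,w) f_*(w) \Big|
 \le \eps, \qquad z \in H_n \setminus F.
\end{equation}
Define $f(z) := \mu^z_{H_n}(\varphi)$ on $H_n \setminus F$, and put
$f := \one_Z$ on $F$ and $f := 0$ off $H_n$. This function is observable on
$G$.

The required bound is clear for $z \in F$. If $z \notin H_n$, then
$\bP_z(\tau_J < \tau_K) = 1$, and it is clear again. Let
$z \in H_n \setminus F$, and consider a path from $z$ that avoids $J$ and
stops on reaching $K$. It lies in $H$, the function $\one_Z$ is constant
along it, and $f_*$ equals $\one_Z(z)$ at each of its vertices. Such a path
is at least as likely for the walk on $H_n$ as for the walk on $G$, because
degrees in $H_n$ are no larger. Since $f_*$ takes only the values $0$ and
$1$, the sum in \eqref{e:approx} differs from $\one_Z(z)$ by at most
$\bP_z(\tau_J < \tau_K)$.
\end{proof}

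\subsection{Classification of the limits}
\label{ssec:classification}

We shall use a standard fact: if a bounded function $u$ on a finite or
recurrent connected graph has finitely supported Laplacian, then
$\sum_y \Delta u(y) = 0$. To see it, note that $u$ is the harmonic extension
of its values on a finite set, and that the walk watched on this set is
reversible.

\begin{lemma}
\label{lem:injective}
Let $G$ be recurrent, and let $a$ and $b$ be potentials. Then $\nu_a = \nu_b$
if and only if $a - b$ is constant on every cycle of $G$.
\end{lemma}

\begin{proof}
Suppose $a - b$ is constant on every cycle. Moving the root of $T$ across a
bridge of $G$ does not change $p_T$: the depths on each side change by a
constant, and both endpoints have threshold $1$ before and after. So for
local $\varphi$, the function $f(w) := \mu^w_G(\varphi)$ takes equal values
at the two ends of each bridge. If $F$ is finite and connected, the same is
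true of the harmonic extension $\hat f$ of $f|_F$, because a bridge not
contained in $F$ has all of $F$ on one side. Delete the bridges of $G$. On
each remaining component, $a - b$ is constant, and $\Delta \hat f$ sums to
zero by the fact above. Hence $\omega^a_F(f) = \omega^b_F(f)$ by
\eqref{e:omega}, and \eqref{e:nu} gives $\nu_a = \nu_b$.

Conversely, suppose $\nu_a = \nu_b$, and let $\{x,y\}$ be an edge on a cycle.
Put $u(z) := \bP_z(\tau_x < \tau_y)$. Take an exhaustion $(F_n)$ with
$x, y \in F_1$, and let
\[
 \rho_n := \tfrac12 \big(\omega^a_{F_n} + \omega^b_{F_n}\big), \qquad
 \sigma_n := \tfrac12 \big(\omega^a_{F_n} - \omega^b_{F_n}\big).
\]
The supports of these measures leave every finite set. So by \eqref{e:nu},
\begin{equation}
\label{e:null}
 \sigma_n(f) \to 0 \quad \text{for every observable function $f$ on $G$.}
\end{equation}
We have $\Delta u(x) = -\Delta u(y) > 0$. Consistency and \eqref{e:omega},
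with $F = \{x,y\}$, give
\begin{equation}
\label{e:edge}
 \sigma_n(u) = \tfrac12 \Delta u(x) \big[ (a-b)(x) - (a-b)(y) \big].
\end{equation}
It therefore suffices to show that $\sigma_n(u) \to 0$. We do this by
applying Lemma \ref{lem:separate} to the sets $Z_t := \{u > t\}$,
$0 < t < 1$.

For $k \le n$, start the walk from $\rho_n$. Up to time $\tau_{F_k}$, the
process $u(R_j)$ is a bounded martingale, and $R_{\tau_{F_k}}$ has law
$\rho_k$. Hence
\[
 \bE_{\rho_n} \big[ (u(R_{\tau_{F_k}}) - u(R_0))^2 \big]
 = \rho_k(u^2) - \rho_n(u^2).
\]
In particular, $\rho_n(u^2)$ decreases, and so it converges. Also, $u$ has
finite Dirichlet energy, since it is the limit of its analogues on $G_V$,
whose energies are at most $\deg x$. Given $\eps > 0$, we can therefore
choose $k$ with two properties. First, $u$ changes by at most $\eps$ along
any edge with an endpoint outside $F_k$. Second, by Doob's inequality,
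\[
 M := \max_{j \le \tau_{F_k}} |u(R_j) - u(R_0)|
 \quad \text{satisfies} \quad
 \bE_{\rho_n} M \le \eps \quad \text{for all $n \ge k$.}
\]

Let $B$ be the maximal $2$-connected subgraph containing the edge $\{x,y\}$.
All paths from a vertex $v$ first meet $B$ at the same vertex $\pi(v)$, and
$u(v) = u(\pi(v))$. Choose a finite $2$-connected set $K \subset B$
containing $\pi(F_k)$; a union of cycles through the edge $\{x,y\}$ will do.
If $\tau_{F_k} < \tau_K$, then $u(R_j)$ is constant between these two times.
Thus $|u(R_j) - u(R_0)| \le M$ for all $j \le \tau_K$.

Let $J_t$ be the set that Lemma \ref{lem:separate} associates with $K$ and
$Z_t$. Since $u$ changes only along edges of $B$, the set $J_t$ lies in
$B \setminus K$, and so is disjoint from $F_k$. Hence $|u - t| \le \eps$ on
$J_t$. It follows that $\tau_{J_t} < \tau_K$ implies
$|t - u(R_0)| \le M + \eps$, and so
\begin{equation}
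\label{e:levels}
 \int_0^1 \bP_{\rho_n}(\tau_{J_t} < \tau_K) \, dt \le 4 \eps,
 \qquad n \ge k.
\end{equation}
On the other hand, $|\sigma_n| \le \rho_n$. So Lemma \ref{lem:separate} and
\eqref{e:null} show that, for each $t$,
\[
 \limsup_{n \to \infty}
 \big[ |\sigma_n(Z_t)| - \bP_{\rho_n}(\tau_{J_t} < \tau_K) \big] \le 0.
\]
Integrate the positive part of the bracket, using bounded convergence. Since
$\sigma_n(u) = \int_0^1 \sigma_n(Z_t) \, dt$, we get
$\limsup_n |\sigma_n(u)| \le 4\eps$ from \eqref{e:levels}. As $\eps$ was
arbitrary, \eqref{e:edge} gives $(a-b)(x) = (a-b)(y)$.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $G$ be any infinite, connected, locally finite simple graph.
\begin{itemize}
\item[(i)] Along an exhaustion $(V_n)$, the measures $\mu_{V_n}$ converge
weakly if and only if $i_{V_n}$ converges on every edge that lies on a cycle.
\item[(ii)] Two such exhaustions give the same limiting measure if and only
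if they give the same limiting currents on these edges.
\end{itemize}
In particular, $\cM$ is a single point if and only if either $G$ is
transient, or $G$ is recurrent and the difference of any two potentials is
constant on every cycle.
\end{theorem}

\begin{proof}
If $G$ is transient, both $\mu_{V_n}$ and $i_{V_n}$ have limits independent
of the exhaustion, by Theorem \ref{thm:transient} and the convergence of
$g_V$. Let $G$ be recurrent. Every subsequence of an exhaustion has a further
subsequence along which $a_{V_n}$ tends to a potential $a$. Along it,
$\mu_{V_n} \to \nu_a$ and $i_{V_n}(x,y) \to a(y) - a(x)$. The claims now
follow from Lemma \ref{lem:injective} and Theorem \ref{thm:recurrent}.
\end{proof}

\begin{remark}
If $G$ is recurrent and has no bridges, then $a \mapsto \nu_a$ is an affine
homeomorphism from the set of potentials onto $\cM$. Simplicity cannot be
dropped. On $\Z$ with every edge doubled, every edge lies on a cycle of
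length two, and the limiting current depends on the exhaustion. Yet for any
sink $z$, the thresholds off $z$ are independent and uniform on $\{1,2\}$.
So by Lemma \ref{lem:local}, all weak limits coincide.
\end{remark}

\subsection{Quasi-transitive graphs with two ends}
\label{ssec:twoends}

Suppose $G$ has two ends, and a group $\Gamma$ of automorphisms acts on it
with finitely many orbits. It is well known that there are then
$\theta \in \Gamma$ and a partition of $G$ into finite \emph{levels} $L_j$,
$j \in \Z$, such that $\theta L_j = L_{j+1}$ and every edge joins equal or
consecutive levels. In particular, $G$ is recurrent. We take $o \in L_0$, and
take the order of the edges to be $\theta$-invariant.

The uniform spanning tree $T$ of $G$ has two ends almost surely
\cite{BLPS01,vEH23}, one in each direction. Let $\varphi$ and $S$ be as in
the proof of Lemma \ref{lem:local}. All vertices far enough to the left have
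the same gate $w^{\rm L}$, and all those far enough to the right have the
same gate $w^{\rm R}$. Therefore $\mu^z_G$ has limits $\muL$ and $\muR$ as
$z$ moves to the left and to the right, namely
\begin{equation}
\label{e:LR}
 \muL(\varphi) = \bE \, \varphi(S,w^{\rm L}), \qquad
 \muR(\varphi) = \bE \, \varphi(S,w^{\rm R}).
\end{equation}
Both are $\theta$-equivariant factors of $T$, which is tail trivial
\cite{BLPS01}. So both are ergodic under $\theta$.

\begin{lemma}
\label{lem:segment}
If the probability that the walk from $o$ exits $V_n$ at a negative level
tends to $t$, then $\mu_{V_n} \to t \muL + (1-t) \muR$. The set $\cM$ is the
segment between $\muL$ and $\muR$.
\end{lemma}

\begin{proof}
Passing to a subsequence, assume $a_{V_n} \to a$. Let
$F := \bigcup_{|j| \le k} L_j$, where $k \ge 1$. Apply \eqref{e:omega} to the
indicator of the negative levels. This shows that $\omega^a_F(L_{-k})$ is the
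limit of the total current from $L_0$ to $L_{-1}$, which is $t$. The
remaining mass is on $L_k$, and \eqref{e:nu} gives the first claim. The
values $t = 0$ and $t = 1$ occur when one side of $V_n$ grows much faster
than the other, and $\cM$ is convex.
\end{proof}

\begin{remark}
On $G_0 \times \Z$ with $|G_0| \ge 2$, every edge lies on a cycle, so
$\muL \ne \muR$ by Theorem \ref{thm:main}. These are the left- and
right-burnable measures, and we recover \cite[Theorem 11]{JL07}. For
$V = G_0 \times \{n, \dots, m\}$, the weight of $\muL$ is $\lim m/(m-n)$.
The two weights are interchanged in the statement in the arXiv version of
\cite{JL07}.
\end{remark}

\section{Measures of maximum entropy}
\label{sec:entropy}

In this section, a group $\Gamma$ of automorphisms acts on $G$ with finitely
many orbits, and $G$ is amenable. Fix finite sets $\Lambda_n$ with
$|\partial \Lambda_n| / |\Lambda_n| \to 0$, where $\partial V$ is the set of
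edges leaving $V$. For a probability measure $\lambda$ on $\Omega$, let
$\Ent_V(\lambda)$ be the Shannon entropy of its marginal on $V$, and put
\[
 h(\lambda) := \limsup_{n \to \infty}
 \frac{\Ent_{\Lambda_n}(\lambda)}{|\Lambda_n|}, \qquad
 \htop := \limsup_{n \to \infty}
 \frac{\log |\Omega_{\Lambda_n}|}{|\Lambda_n|}.
\]
When $\Gamma$ acts freely and $\lambda$ is invariant, these are the usual
entropies per site, and do not depend on $(\Lambda_n)$. A \emph{measure of
maximum entropy} is a $\Gamma$-invariant $\lambda$ with
$h(\lambda) = \htop$.

\begin{lemma}
\label{lem:attain}
Every $\lambda \in \cM$ is carried by $\Omega$ and satisfies
$h(\lambda) = \htop$.
\end{lemma}

\begin{proof}
Restrictions of recurrent configurations are recurrent, which gives the first
claim. For finite $A$, let $\kappa(A)$ be the number of ways to choose a
spanning tree in each component of $A$. Let $V \supset A$, and let $T$ be a
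spanning tree of $G_V$. In each component of $A$, keep the parent edge of one
vertex of least depth, and replace the other parent edges by any spanning
tree of the component, directed towards that vertex. The result is a spanning
tree of $G_V$, since the old depths of the chosen vertices strictly decrease
along any directed path.

So, given the parent edges outside $A$, there are at least $\kappa(A)$
equally likely choices of the parent edges in $A$. By Lemma \ref{lem:delay},
they give distinct patterns on $A$. Hence every pattern on $A$ has
$\mu_V$-probability at most $1/\kappa(A)$, and
$\Ent_A(\lambda) \ge \log \kappa(A)$.

Each spanning tree of $G_A$ arises from one of the $\kappa(A)$ forests by
deleting at most $|\partial A|$ edges and adding a subset of $\partial A$.
Therefore
\[
 |\Omega_A| \le \kappa(A) \, 2^{|\partial A|}
 \sum_{j \le |\partial A|} \binom{|A|}{j}.
\]
For $A = \Lambda_n$, the right side is
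$\kappa(\Lambda_n) e^{o(|\Lambda_n|)}$.
\end{proof}

For the converse, we show that atypical frequencies are exponentially
unlikely under $\mu_V$. We use the following case of
\cite[Theorem 3.1]{PP14}. Let $T$ be the uniform spanning tree of $G_V$, and
let $f$ be a function of edge sets that changes by at most $\ell$ when one
edge is added or removed. Then
\begin{equation}
\label{e:PP}
 \bP\big( |f(T) - \bE f(T)| \ge t \big)
 \le 2 \exp\big( - t^2 / (8 \ell^2 |V|) \big).
\end{equation}
This does not apply directly to frequencies of patterns. When the wired
spanning forest is disconnected, as on $\Z^d$ with $d \ge 5$, thresholds
compare depths in different trees, and these comparisons are not local.
We get around this by resampling inside closed sets.

\begin{lemma}
\label{lem:ld-one}
Suppose every tree of the wired spanning forest of $G$ has one end almost
surely, so that $\cM = \{\mu\}$ by \cite{JW14}. For each pattern $\xi$ and
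$\eps > 0$, there are a finite set $K'$ and constants $C, c > 0$ with the
following property. If $\gamma_1, \dots, \gamma_m \in \Gamma$, and the sets
$\gamma_i K'$ are disjoint subsets of a finite set $V$, then
\[
 \mu_V \Big( \Big| \frac1m \sum_{i=1}^m \one_{\gamma_i \xi} - \mu(\xi) \Big|
 > 5\eps \Big) \le C e^{-c m^2 / |V|}.
\]
\end{lemma}

\begin{proof}
Let $\xi$ be a pattern on $A$. In the wired spanning forest, the vertices
whose path to infinity meets $A$ form a finite closed set. So there is a
finite set $K$ for which the local event
\[
 \cE := \{ \text{some $U$ with $A \subset U \subset K$ is closed} \}
\]
has probability greater than $1 - \eps$. Choose $K' \supset \bar K$ such
that, for every finite $V \supset K'$, we have
$|\mu_V(\xi) - \mu(\xi)| < \eps$, and $\cE$ has probability greater than
$1 - \eps$ for the uniform spanning tree $T$ of $G_V$.

Let $\cU$ range over the nonempty families of sets $U$ with
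$A \subset U \subset K$. Write $U_*$ for the intersection of the members of
$\cU$, and $\cE_\cU$ for the event that they are all closed. Define
\[
 X_i := \one\{ p_T \in \gamma_i \xi \}, \quad
 Y_i := 1 - \one_{\gamma_i \cE}, \quad
 f_i := \sum_{\cU} (-1)^{|\cU|+1} \one_{\gamma_i \cE_\cU} \, \mu_{U_*}(\xi).
\]
By inclusion--exclusion,
\begin{equation}
\label{e:decomp}
 \sum_i X_i = \sum_i f_i + \sum_i X_i Y_i
 + \sum_{\cU} (-1)^{|\cU|+1} N_\cU,
\end{equation}
where
$N_\cU := \sum_i \one_{\gamma_i \cE_\cU} \big( X_i - \mu_{U_*}(\xi) \big)$.

Fix $\cU$. The event $\gamma_i \cE_\cU$ is determined by the parent edges of
the vertices in $\gamma_i (\bar K \setminus U_*)$, and it implies that
$\gamma_i U_*$ is closed. Condition on the set $I$ of indices for which this
event occurs, and on the parent edges outside
$\bigcup_{i \in I} \gamma_i U_*$. This union is closed, and its parts are
mutually non-adjacent. By Lemma \ref{lem:closed}, the variables $X_i$,
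$i \in I$, are conditionally independent with mean $\mu_{U_*}(\xi)$. Hence
$\bE N_\cU = 0$, and Hoeffding's inequality applies to $N_\cU$. There are
finitely many $\cU$, so the last sum in \eqref{e:decomp} has mean zero and
exceeds $\eps m$ in absolute value with probability at most $C e^{-cm}$.

The sums $\sum_i f_i$ and $\sum_i Y_i$ are functions of the edge set of $T$,
with Lipschitz constants that depend only on $K$. By \eqref{e:PP}, each is
within $\eps m$ of its mean, except with probability $C e^{-c m^2/|V|}$. In
that case, both $\sum_i X_i Y_i$ and its mean lie in $[0, 2\eps m]$. Outside
the exceptional events, \eqref{e:decomp} therefore shows that $\sum_i X_i$ is
within $4\eps m$ of its mean. Since $|\bE X_i - \mu(\xi)| < \eps$ and
$m \le |V|$, the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:ld-two}
Suppose $G$ has two ends, and let $V := L_1 \cup \dots \cup L_n$. Let
$\varphi$ be a local function with $|\varphi| \le 1$, let $\varphi_i$ be its
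translate by $\theta^i$, and put
$\beta := \max\{ \muL(\varphi), \muR(\varphi) \}$. For each $\eps > 0$ there
are $r$ and $c > 0$ such that, for all large $n$,
\[
 \mu_V \Big( \sum_{r < i \le n-r} \varphi_i > (\beta + 5\eps) n \Big)
 \le e^{-cn}.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ depend on a set $A \supset L_0$, and let $S$ be the subtree
spanned by $\bar A$. For $j < r$, let $\cG$ be the event that
\begin{itemize}
\item $\bar A \cup L_{-j} \cup L_j$ is connected by edges of $T$ within the
levels $-r, \dots, r$;
\item $S$ lies strictly between the levels $-j$ and $j$;
\item all vertices of $L_{-j}$ have the same gate $w^{\rm L}$, and all
vertices of $L_j$ have the same gate $w^{\rm R}$.
\end{itemize}
This event depends only on the edges within the levels $-r, \dots, r$. So do
$f^{\rm L} := \one_\cG \, \varphi(S,w^{\rm L})$ and
$f^{\rm R} := \one_\cG \, \varphi(S,w^{\rm R})$. Choose $j$, and then $r$, so
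large that $\cG$ has probability greater than $1 - \eps$ on $G$. By
\eqref{e:LR}, both functions then have mean at most $\beta + \eps$.

Now let $T$ be the uniform spanning tree of $G_V$, and let $i$ range over
$r < i \le n - r$. Call $i$ \emph{good} if $\theta^i \cG$ occurs. For good
$i$, the set $\theta^i \bar A$ lies in a single component of
$T \setminus \{s\}$. Call $i$ \emph{left} or \emph{right} according to the
side on which this component is attached to $s$. If $i$ is left, the path to
$s$ crosses $L_{i-j}$, so $\varphi_i(p_T)$ equals the translate
$f^{\rm L}_i$. Similarly, it equals $f^{\rm R}_i$ if $i$ is right. If
$i < i'$ are good and $i'$ is left, then the path from $L_{i'}$ to $s$ meets
$L_i$, so $i$ is left too. Hence
\[
 \sum_i \varphi_i(p_T)
 \le \max_{0 \le k \le n}
 \Big( \sum_{i \le k} f^{\rm L}_i + \sum_{i > k} f^{\rm R}_i \Big)
 + \big| \{ i : i \text{ is not good} \} \big|.
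\]
By weak convergence of the wired trees, each of the $n+1$ expressions in the
maximum has mean at most $(\beta + \eps) n + o(n)$, uniformly in $k$. The
last term has mean at most $\eps n + o(n)$. All of them have Lipschitz
constants bounded in $n$. Now apply \eqref{e:PP} and a union bound.
\end{proof}

An amenable quasi-transitive graph is unimodular and has one or two ends;
see \cite{LP16}. If it has one end, then so does every tree of its wired
spanning forest. This is due to Aldous and Lyons \cite[Theorem 7.2]{AL07} in
the transient case, and to van Engelenburg and Hutchcroft \cite{vEH23} in the
recurrent case; both extend results of \cite{BLPS01}. So one of the last two
lemmas always applies.

\begin{theorem}
\label{thm:entropy}
Let $G$ be amenable, and let $\Gamma$ act with finitely many orbits. The
measures of maximum entropy on $\Omega$ are exactly the $\Gamma$-invariant
elements of $\cM$. More explicitly:
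\begin{itemize}
\item[(i)] If $G$ has one end, for example if $G = \Z^d$ with $d \ge 2$, then
$\mu = \lim \mu_V$ is the only measure of maximum entropy.
\item[(ii)] If $G$ has two ends and $\Gamma$ fixes both, then the measures of
maximum entropy are the convex combinations of $\muL$ and $\muR$, and the
ergodic ones are $\muL$ and $\muR$.
\item[(iii)] If $G$ has two ends and some element of $\Gamma$ exchanges them,
then $(\muL + \muR)/2$ is the only measure of maximum entropy.
\end{itemize}
\end{theorem}

\begin{proof}
Invariant elements of $\cM$ have maximum entropy by Lemma \ref{lem:attain}.
Conversely, let $\lambda$ have maximum entropy. The relative entropy of its
marginal on $\Lambda_n$ with respect to $\mu_{\Lambda_n}$ is
$D_n := \log |\Omega_{\Lambda_n}| - \Ent_{\Lambda_n}(\lambda)$. Along a
subsequence, $D_n = o(|\Lambda_n|)$. If $\cE_n$ are events depending on
$\Lambda_n$ with $\mu_{\Lambda_n}(\cE_n) \le e^{-c |\Lambda_n|}$, then the
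entropy inequality gives
\begin{equation}
\label{e:entropy}
 \lambda(\cE_n) \le \frac{D_n + \log 2}{c |\Lambda_n|} \to 0
\end{equation}
along this subsequence.

\emph{Case 1: $G$ has one end.} Fix $\xi$ and $\eps$, and take $K'$ from
Lemma \ref{lem:ld-one}. Degrees are bounded, every vertex is within a bounded
distance of the orbit $\Gamma o$, and only $o(|\Lambda_n|)$ vertices of
$\Lambda_n$ are within a given distance of its complement. So we can greedily
choose $m \ge c' |\Lambda_n|$ disjoint sets $\gamma_i K'$ in $\Lambda_n$,
where $c' > 0$ does not depend on $n$. By invariance,
$m^{-1} \sum_i \one_{\gamma_i \xi}$ has $\lambda$-mean $\lambda(\xi)$.
Lemma \ref{lem:ld-one} and \eqref{e:entropy} now give
$|\lambda(\xi) - \mu(\xi)| \le 5\eps$. Hence $\lambda = \mu$.

\emph{Case 2: $G$ has two ends.} The measure $\lambda$ is invariant under the
free action generated by $\theta$, so we may compute entropies with
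$\Lambda_n = L_1 \cup \dots \cup L_n$. Lemma \ref{lem:ld-two} and
\eqref{e:entropy} give
$\lambda(\varphi) \le \max\{ \muL(\varphi), \muR(\varphi) \}$ for every local
$\varphi$. By the Hahn--Banach theorem, $\lambda$ lies on the segment between
$\muL$ and $\muR$, which is $\cM$ by Lemma \ref{lem:segment}. An automorphism
fixes or exchanges $\muL$ and $\muR$ according as it fixes or exchanges the
ends. Since both measures are ergodic under $\theta$, this proves (ii) and
(iii).
\end{proof}

\end{document}
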